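\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\calt}{\mathcal{T}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Der}{Der}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\title{An undecidability theorem for cobordism categories}
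\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every projective variety $X$ over $\IQ$ we construct a smooth bundle of closed, simply connected $10$-manifolds over $S^3$ which is a fiberwise boundary if and only if $X$ has a rational point. We also show that the cobordism group of $10$-manifold bundles over $S^3$ has infinite rank, although the corresponding Thom spectrum predicts a finite group. Both results extend to all odd spheres of dimension at least three. Together with the recent Diophantine definition of $\IZ$ in $\IQ$, the first implies that the path components of the parametrized cobordism category cannot be distinguished by an algorithm. The main tool is an obstruction of Casson--Gordon type, obtained from twisted de Rham cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a finite complex. A smooth bundle of closed oriented $d$-manifolds over $B$ \emph{bounds} if it is the fiberwise boundary of a smooth bundle of compact oriented manifolds over the same base. We denote the resulting cobordism group by $\Omega_d(B)$. Transversality produces manifolds but not fiber bundles, so the Pontryagin--Thom method does not compute this group. The following is known:
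\begin{enumerate}
\item Over a point, characteristic numbers are complete invariants, by Thom \cite{Thom} and Wall \cite{Wall}.
\item Over the circle, $\Omega_d(B)$ is the bordism group of diffeomorphisms. Kreck \cite{Kreck} showed that for $d\geq 4$ a class is determined by the bordism classes of fiber and total space, together with the Witt class of the monodromy on middle homology. Another proof is due to Quinn \cite{Quinn}.
\item In general, $\Omega_d(B)$ is the group of path components of the parametrized cobordism category of Raptis--Steimle \cite{RS}; see also \cite[5.2]{Ayala}. Its homotopy type is left open in \cite[section 2]{RS}. Coassembly and the theorem of Galatius--Madsen--Tillmann--Weiss \cite{GMTW} provide a homomorphism
\begin{equation}\label{eq:coassembly}
\Omega_d(B)\to [B,\Omega^{\infty-1}MTSO(d+1)]
\end{equation}
into a finitely generated group.
\end{enumerate}

Steimle \cite{Steimle} proved his additivity theorem in order to compare cobordism-like categories that lack transversality, expecting that a direct computation of such categories is mostly out of reach. For bundles over a simply connected base, (i) and (ii) suggest more optimism. There is no monodromy, so one would guess that characteristic classes give a classification, at least rationally and when the fiber has large dimension.

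We show that this guess is wrong, and that the pessimistic expectation holds in the literal, algorithmic sense. Throughout the paper,
\[
n\geq 3 \text{ is odd},\qquad d>2,\qquad d\equiv 2 \pmod{4(n-1)}.
\]
The first case is that of $10$-manifolds over $S^3$.

\begin{theorem}\label{thm:points}
For every projective variety $X$ over $\IQ$ there is a smooth bundle $E_X\to S^n$, whose fiber is a $d$-dimensional, $3$-connected connected sum of products of two spheres, such that the following are equivalent:
\begin{enumerate}
\item $X$ has a rational point.
\item $E_X$ bounds.
\item $E_X$ is the boundary of a fibration by finite oriented Poincar\'e pairs.
\end{enumerate}
\end{theorem}

In view of (iii), one may equally use PL or topological cobordisms. For $(n,d)=(3,10)$ the fibers are connected sums of copies of $S^4\times S^6$ and $S^5\times S^5$.

\begin{theorem}\label{thm:rank}
The group $\Omega_d(S^n)$ has infinite rank.
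\end{theorem}

In contrast, the target of \eqref{eq:coassembly} is finite in these cases, since $BSO(d+1)$ has no rational homology in the degrees $d$ and $d+n$.

Theorem \ref{thm:points} reduces Hilbert's tenth problem over $\IQ$ to the cobordism problem for bundles. A negative solution of the former was recently given in \cite{OAI}, and Bhargava--Burungale \cite{BB} then showed that $\IZ$ is Diophantine in $\IQ$. The latter preprint is used for the following consequence, and nowhere else.

\begin{corollary}\label{cor:undecidable}
There is a closed $3$-connected $d$-manifold $M$ such that no algorithm decides, for an element of the finitely generated abelian group $\pi_{n-1}\Diff(M)$, whether the associated bundle over $S^n$ bounds.
\end{corollary}

Undecidability in simply connected topology is known for the extension of maps \cite{CKMVW} and for immersions and embeddings \cite{MW}. In those problems the spaces are given, and the unknown is a map between them. Here the unknown includes the fiber of the null-cobordism, which may have any homology and any fundamental group. The main difficulty is to find an obstruction that applies to all such fibers.

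We call this obstruction the parity principle. A class $t$ in the middle cohomology of the fiber defines a twisted de Rham cohomology group, and the Wang homomorphism of the bundle has a twisted version $T_t$ acting on it. The ordinary Wang homomorphism is nilpotent, but $T_t$ need not be. We show that if the bundle bounds, then for all non-zero $t$ in some Lagrangian, every purely imaginary eigenvalue of $T_t$ has even multiplicity.

The shape of this statement is borrowed from classical knot concordance: Casson and Gordon \cite{CG} twist by characters in a metabolizer, and Kirk and Livingston \cite{KL} turn this into a condition on twisted Alexander polynomials. Twisted de Rham cohomology is due to Rohm--Witten \cite{RoW}; see also \cite{AS}. Our bundles are sums of the barbell families of Budney--Gabai \cite{BG}, and the construction of null-cobordisms uses calculations of Berglund--Madsen \cite{BM} and Randal-Williams \cite{RW}.

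Our method does not cover even-dimensional spheres, in particular $S^2$, nor the remaining fiber dimensions.

\section{The parity principle}\label{sec:parity}

Write $e=n-1$ and $d=2j$. Then $j=me+1$ for an even integer $m\geq 2$. Put
\[
l=(j+n)/2,\qquad a_k=l+ke\quad (0\leq k\leq m-1).
\]
We have $4\leq l<j$ and $l\geq e+2$, and
\begin{equation}\label{eq:numbers}
a_k+a_{m-1-k}=d,\qquad a_k\equiv 1+e/2 \pmod e,\qquad l+j-1=d-l+e .
\end{equation}
In particular all $a_k$ have the parity of $l$, and none is congruent to $j$ modulo $e$.

\begin{definition}
A \emph{model manifold} is an oriented connected sum $M$ of $g\geq 1$ copies of $S^j\times S^j$ and of any number of copies of each $S^{a_k}\times S^{d-a_k}$, $0\leq k<m/2$.
\end{definition}

Let $M$ be a model manifold, let $0\neq t\in H^j(M;\IQ)$, and let $h$ be a closed real form representing $t$. Since $j$ is odd, $d_h=d+ih\wedge$ is a differential on the complex-valued forms on $M$. We denote its cohomology by $H_t$. It carries the sesquilinear pairing
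\[
(\alpha,\alpha')=\int_M\alpha\wedge\overline{\alpha'} .
\]
If $h$ is replaced by $h-d\gamma$, we identify the two groups by the isometry $\alpha\mapsto e^{i\gamma}\alpha$.

Let $V=\bigoplus_k H^{a_k}(M;\IC)$, and let $t^\perp\subset H^j(M;\IC)$ be the annihilator of $t$ under the cup product. If a closed form $y$ represents a homogeneous element of $V\oplus t^\perp$, then $h\wedge y=dw$ for some form $w$, and we put
\[
\hat y=y-iw .
\]
This is a $d_h$-cocycle, because $h\wedge w$ has degree greater than $d$.

\begin{lemma}\label{lem:twisted}
\leavevmode
\begin{enumerate}
\item The rule $y\mapsto\hat y$ induces an isomorphism $V\oplus (t^\perp/\IC t)\to H_t$. It preserves the pairings and does not depend on $h$. In particular the pairing on $H_t$ is non-degenerate.
\item Multiplication by a closed form of even degree, strictly between $0$ and $j$, is zero on $H_t$.
\end{enumerate}
\end{lemma}

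An element $\varphi\in\pi_e\Diff(M)$ determines a bundle $E_\varphi\to S^n$ by clutching. We represent $\varphi$ by a smooth map $\mu\colon S^e\times M\to M$ which is the projection on $O\times M$, for a closed disk $O$ around the base point. Pull-backs along projections are omitted from the notation. Since $H^{j-e}(M)=0$, there is a real $(j-1)$-form $\xi$ on $S^e\times M$ which vanishes on $O\times M$ and satisfies $d\xi=\mu^*h-h$. Then $e^{i\xi}\mu^*$ commutes with $d_h$, and we define
\[
T_t(\varphi)\colon H_t\to H_t,\qquad \alpha\mapsto\int_{S^e}e^{i\xi}\mu^*\alpha .
\]

\begin{lemma}\label{lem:operator}
The operator $T_t(\varphi)$ is independent of the choices, additive in $\varphi$, and skew-adjoint.
\end{lemma}

\begin{definition}
The bundle $E_\varphi$ \emph{bounds up to homotopy} if there are a finite oriented Poincar\'e pair $(W,M)$ of dimension $d+1$ and a map $\Phi\colon S^e\times W\to W$ which restricts to $\mu$ on $S^e\times M$ and to the identity on $*\times W$.
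\end{definition}

This condition holds if $E_\varphi$ bounds, or if it is the boundary of a fibration by finite oriented Poincar\'e pairs: one takes the clutching map and applies homotopy extension.

\begin{theorem}[Parity principle]\label{thm:parity}
Suppose that $E_\varphi$ bounds up to homotopy. Then there is a Lagrangian $L\subset H^j(M;\IQ)$ such that, for every non-zero $t\in L$, each purely imaginary eigenvalue of $T_t(\varphi)$ has even algebraic multiplicity.
\end{theorem}

\begin{remark*}
The Lagrangian consists of the classes that extend over $W$. Such a class need not extend over the total space of the null-cobordism, and then $T_t$ has no counterpart on $W$. The proof replaces it by a connection in an auxiliary variable.
\end{remark*}

\section{Proof of the parity principle}

We fix a real $e$-form $\eta$ on $S^e$, supported in the interior of $O$, with integral $1$.

\subsection{The twisted operator}

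\begin{proof}[Proof of Lemma \ref{lem:twisted}]
An exact form $dy$ of degree greater than $j+1$ equals $d_hy$. A form of degree $d$ is, up to an exact form, equal to $ih\wedge y=d_hy$ for a closed $y$, because $t\neq0$. So both kinds of forms vanish in $H_t$.

Two choices of $w$ differ by a closed form of degree at least $l+j-1>d-l$, and such a form is of one of these two kinds. If $y=dy_0$, we may take $w=-h\wedge y_0$, and then $\hat y=d_hy_0$. Hence the map in (i) is well-defined on $V\oplus t^\perp$. It is compatible with a change of $h$, since $e^{i\gamma}\hat y=y-i(w-\gamma\wedge y)$. It preserves the pairings, since every term of $\hat y\wedge\overline{\hat y'}$ other than $y\wedge\overline{y'}$ has degree at least $2l+j-1>d$.

The filtration by degree gives a spectral sequence from $H^*(M;\IC)$ to $H_t$. Its first non-zero differential is multiplication by $it$, with homology $V\oplus(t^\perp/\IC t)$. The cocycles $\hat y$ show that all later differentials vanish. This proves (i).

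For (ii), exact forms act by zero, so we may assume that the form $\beta$ has degree at least $l$. Then $\beta\wedge\hat y=\beta\wedge y$ has degree at least $2l>j+1$. It is exact or of degree $d$, because $M$ is a connected sum of products of two spheres. So it vanishes in $H_t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:operator}]
Let $\xi'$ be a closed even form on $S^e\times M$ that vanishes on $O\times M$. It is cohomologous to $\eta\wedge\beta$ for a closed form $\beta$ on $M$, so $e^{i\xi'}$ is cohomologous to $1+i\eta\wedge\beta$. Over the support of $\eta$ we have $e^{i\xi}\mu^*\alpha=\alpha$. Therefore
\begin{equation}\label{eq:change}
\int_{S^e}e^{i(\xi+\xi')}\mu^*\alpha=\int_{S^e}e^{i\xi}\mu^*\alpha+i\beta\wedge\alpha\quad\text{in }H_t .
\end{equation}
If $\xi'$ has degree $j-1$, the last term vanishes by Lemma \ref{lem:twisted} (ii). This shows independence of $\xi$. When $h$ is replaced by $h-d\gamma$, we may replace $\xi$ by $\xi-\mu^*\gamma+\gamma$, which conjugates the operator by $e^{i\gamma}$. Homotopy invariance follows by applying the construction over $S^e\times[0,1]$ and using Stokes' theorem.

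For additivity, represent the two summands by families supported in disjoint open disks of $S^e$. Since $H^{j-e}(M)=0$, their forms $\xi$ can be supported over the same disks, and the integral becomes a sum.

Finally, $e^{i\xi}\mu^*\alpha$ is $d_h$-cohomologous to $\alpha+\eta\wedge T_t\alpha$, by the K\"unneth theorem. Hence
\[
(T_t\alpha,\alpha')+(\alpha,T_t\alpha')=\int_{S^e\times M}\mu^*(\alpha\wedge\overline{\alpha'}),
\]
which is zero because $M$ has no forms of degree $d+e$.
\end{proof}

\subsection{The connection}

Let $(W,M)$ and $\Phi$ be given. We may assume that $W$ is connected. Replacing it up to homotopy equivalence relative to $M$, we may assume that $W$ is a compact smooth manifold, of some dimension, which contains $M$ as a submanifold. We may further assume that $\Phi$ is smooth and is the projection on $O\times W$.

Let $L$ be the image of $H^j(W;\IQ)\to H^j(M;\IQ)$. It is a Lagrangian by duality. Fix $0\neq t\in L$ and an extension $t_0\in H^j(W;\IQ)$. Define classes $t_k\in H^{j-ke}(W;\IQ)$ for $k\leq m$ by
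\[
\Phi^*t_k=t_k+[\eta]\cup t_{k+1},
\]
and represent them by closed real forms $h_k$. By \eqref{eq:numbers} we can arrange $h_k|_M=0$ for $k\geq1$. We put $h=h_0|_M$.

For $0\leq k<m$ choose a real form $\xi_k$ of degree $(m-k)e$ on $S^e\times W$ with
\[
d\xi_k=\Phi^*h_k-h_k-\eta\wedge h_{k+1}.
\]
Let $\zeta$ be a primitive of $\eta$ on $O$. The form $\xi_k+\zeta\wedge h_{k+1}$ is closed on $O\times W$, so it extends to a closed form on $S^e\times W$. Subtracting this extension, we achieve $\xi_k=-\zeta\wedge h_{k+1}$ on $O\times W$. Then $\xi_k$ vanishes on $O\times M$, and $\eta\wedge\xi_k=0$.

The last form $h_m$ has degree one, and we treat it by passing to a cover. Choose an integer $N>0$ such that $Nh_m$ has integral periods. The resulting map $W\to\IR/\IZ$, normalized to vanish on $M$, defines a principal $\IZ$-cover $\tilde W\to W$, possibly disconnected. It carries a real function $f$ with
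\[
df=h_m,\qquad \tau f=f+1/N,
\]
where $\tau$ denotes pull-back along the generating deck transformation. The preimage of $M$ is $\tilde M=M\times\IZ$, and $f=0$ on $M\times 0$. As $S^e$ is simply connected, $\Phi$ lifts to an equivariant, hence proper, map $S^e\times\tilde W\to\tilde W$ which is the projection over $O$. We denote it by $\Phi$ as well.

Introduce a variable $s$ and put
\[
h(s)=\sum_{k=0}^{m-1}\frac{s^k}{k!}\,h_k,\qquad
\xi(s)=\sum_{k=0}^{m-1}\frac{s^k}{k!}\,\xi_k+\frac{s^{m-1}}{(m-1)!}\,f\eta .
\]
With $h'(s)$ the derivative in $s$, we have on $S^e\times\tilde W$
\begin{equation}\label{eq:xi}
d\xi(s)=\Phi^*h(s)-h(s)-\eta\wedge h'(s),\qquad \eta\wedge\xi(s)=0 .
\end{equation}
Let $C=\Omega^*_c(\tilde W;\IC)[s]$ consist of the polynomials with compactly supported forms as coefficients. It is a complex of $\IC[s,\tau^{\pm1}]$-modules under $D=d+ih(s)\wedge$. Define
\[
G\colon C\to C,\qquad G\alpha=\int_{S^e}e^{i\xi(s)}\Phi^*\alpha .
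\]
The first equation in \eqref{eq:xi} gives
\[
\bigl(D+i\eta\wedge h'(s)\bigr)\,e^{i\xi(s)}\Phi^*\alpha=e^{i\xi(s)}\Phi^*D\alpha .
\]
Integrating over $S^e$ and using the second equation, we get $GD-DG=ih'(s)\wedge$. The operator $\partial/\partial s$ has the same commutator with $D$. Hence
\[
\nabla=\partial/\partial s-G
\]
commutes with $D$.

Put $\kappa=1/(N(m-1)!)$. From $\tau\xi(s)=\xi(s)+\kappa s^{m-1}\eta$ we get $\tau G=G\tau+i\kappa s^{m-1}\tau$. So $\nabla$ satisfies the Leibniz rule for the derivation $\delta$ of $\IC[s,\tau^{\pm1}]$ given by
\[
\delta s=1,\qquad \delta\tau=i\kappa s^{m-1}\tau .
\]
We extend scalars to the field $\IK=\IC(s,\tau)$.

All these operators restrict to $\tilde M$. There the differential is $d_h$, and the cohomology is $H_t\otimes\IK$. On $S^e\times M$ the form $\xi_0$ is an admissible choice of $\xi$. For $k\geq1$ the form $\xi_k$ is closed on $S^e\times M$, and cohomologous to $\eta\wedge\beta_k$ with $\beta_k$ of degree $(m-k-1)e$. By \eqref{eq:change} and Lemma \ref{lem:twisted} (ii), only the constant $\beta_{m-1}$ contributes to $G$. Thus
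\[
\nabla=\delta-T_t(\varphi)-ibs^{m-1}\quad\text{on }H_t\otimes\IK
\]
for some $b\in\IR$. Let $\Lambda\subset H_t\otimes\IK$ be the image of the cohomology of $C\otimes\IK$. It is a $\IK$-subspace invariant under $\nabla$, and therefore under $\delta-T_t(\varphi)$.

\subsection{Duality}

Give $\IK$ the involution which extends complex conjugation by $\bar s=s$ and $\bar\tau=\tau^{-1}$, and extend the pairing sesquilinearly to $H_t\otimes\IK$.

\begin{lemma}\label{lem:lagrangian}
$\Lambda=\Lambda^\perp$.
\end{lemma}

\begin{proof}
Let $C_0\subset C$ be the kernel of restriction to $\tilde M$. Lift a smooth relative fundamental cycle of $(W,M)$ to a locally finite chain $z$ on $\tilde W$, and consider
\[
C\times C_0\to\IC[s,\tau^{\pm1}],\qquad (\alpha,\alpha')\mapsto\sum_{k\in\IZ}\tau^{-k}\int_z(\tau^k\alpha)\wedge\overline{\alpha'} .
\]
Since $h(s)$ is real and odd,
$d(\alpha\wedge\overline{\alpha'})=D\alpha\wedge\overline{\alpha'}+(-1)^{|\alpha|}\alpha\wedge\overline{D\alpha'}$.
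So the pairing defines a chain map from $C\otimes\IK$ to the conjugate dual of $C_0\otimes\IK$.

Filter both complexes by degree. The filtrations are finite and all terms of $h(s)$ have degree at least $3$. Hence the spectral sequences begin with the cohomology of $d$, where the map is the duality isomorphism of $(W,M)$ with coefficients in the rank one local system $\IK$. It follows that the pairing is perfect on $D$-cohomology.

By Stokes' theorem, the connecting map $H_t\otimes\IK\to H(C_0\otimes\IK)$ is adjoint to restriction, up to sign. Its kernel is therefore $\Lambda^\perp$. By exactness this kernel is also $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parity}]
For $\lambda\in\IC$ let $\IK_\lambda$ be the differential module $(\IK,\delta-\lambda)$. These simple modules are pairwise non-isomorphic. Indeed, suppose that $\delta u=\lambda u$ with $0\neq u\in\IK$, and let $u_0(s)\tau^k$ be the lowest term in the Laurent expansion of $u$ in $\tau$. Then
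\[
u_0'/u_0+ik\kappa s^{m-1}=\lambda .
\]
Since $u_0'/u_0$ vanishes at $s=\infty$ and $m\geq2$, we get $k=0$ and $\lambda=0$.

Let $H_{t,\lambda}$ be the generalized $\lambda$-eigenspace of $T_t(\varphi)$. Under $\delta-T_t(\varphi)$, all composition factors of $H_{t,\lambda}\otimes\IK$ are isomorphic to $\IK_\lambda$. Different summands thus have no composition factor in common, so the submodule $\Lambda$ is the sum of its intersections $\Lambda_\lambda$ with them.

By skew-adjointness, $H_{t,\lambda}$ is orthogonal to $H_{t,\lambda'}$ unless $\lambda'=-\bar\lambda$. For $\lambda\in i\IR$ it is therefore a non-degenerate orthogonal summand. By Lemma \ref{lem:lagrangian}, $\Lambda_\lambda$ is its own annihilator in $H_{t,\lambda}\otimes\IK$. Hence $\dim H_{t,\lambda}$ is even.
\end{proof}

\section{Barbell families}\label{sec:barbell}

A sphere with trivialized normal bundle in a stably framed manifold inherits a stable framing. We call the sphere \emph{flat} if this stable framing extends over the disk. We write $y(A)$ for the integral of a form $y$ over $A$.

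Let $a+b=d+e$ with $a,b\leq d-2$, and let
\[
P_{a,b}=(S^a\times D^{d-a})\,\natural\,(S^b\times D^{d-b}),
\]
with core spheres $A$ and $B$. The family in the next lemma is the barbell family of \cite[section 2]{BG}. We include its construction in order to verify the two properties we need.

\begin{lemma}\label{lem:barbell}
There is $\beta\in\pi_e\Diff_\partial(P_{a,b})$, with action map $\mu$, such that:
\begin{enumerate}
\item For closed forms $y,y'$ on $P_{a,b}$,
\[
\int_{S^e\times P_{a,b}}\mu^*y\wedge y'=y(A)\,y'(B)-(-1)^{ab}\,y(B)\,y'(A).
\]
\item In a stable framing for which $A$ and $B$ are flat, the derivative of $\beta$ is a nullhomotopic map $S^e\wedge(P_{a,b}/\partial P_{a,b})\to SO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=d-a-1$ and $q=d-b-1$. Let $D=D^p\times D^q\times 2D^{n+1}$, a $d$-disk with coordinates $(u_1,u_2,u_3)$. For a base point $z_*\in S^n$, consider the disks
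\[
\Delta_1=D^p\times0\times z_*,\qquad \Delta_2=0\times D^q\times0,
\]
with thin tubular neighborhoods $\nu_1$ and $\nu_2$. The complement $P$ of $\nu_1\cup\nu_2$ is $P_{a,b}$, with $A$ and $B$ the two meridians.

Choose $\chi\colon D^p\to[0,1]$ equal to $1$ on $\frac12D^p$ and to $0$ near the boundary. The maps
\[
\epsilon_z(u_1,u_2,u_3)=\bigl(u_1,u_2,u_3+\chi(u_1)(z-z_*)\bigr),\qquad z\in S^n,
\]
form a based family of embeddings $\nu_1\to D-\nu_2$. Pull it back to $D^n$ and apply isotopy extension. This gives $F\colon D^n\to\Diff_\partial(D-\nu_2)$ whose restriction to $S^e=\partial D^n$ fixes $\nu_1$. Let $\beta$ be this restriction.

The derivative of $F$ is the identity along the boundary of $D-\nu_2$. On $\nu_1$ it lies in a contractible group of unipotent matrices. It therefore provides the nullhomotopy in (ii) for the Euclidean framing. In this framing the meridians are flat, and flatness determines the stable framing of $P\simeq S^a\vee S^b$ up to homotopy.

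Denote the integral in (i) by $I(y,y')$. It is additive in $\beta$, depends only on the cohomology classes, and vanishes unless the degrees add up to $d+e$. Substituting the pointwise inverse of the family, which represents $-\beta$, gives
\[
I(y,y')=-(-1)^{|y||y'|}I(y',y).
\]
Let $\alpha_A$ and $\alpha_B$ be the angular forms around $\Delta_1$ and $\Delta_2$. They are closed on $D-\nu_1$ and on $D-\nu_2$ respectively, and they represent the classes dual to $A$ and $B$.

The family $\beta$ becomes trivial on $D-\nu_2$ by construction. It becomes trivial on $D-\nu_1$ too, since as a family of embeddings into $D$ the $\epsilon_z$ extend over $z\in D^{n+1}$. Hence $I(\alpha_A,\alpha_A)=I(\alpha_B,\alpha_B)=0$.

Extend $\alpha_A$ over $\nu_1$ so that its differential is a Thom form of $\Delta_1$. Stokes' theorem on $D^n\times(D-\nu_2)$ gives
\[
I(\alpha_B,\alpha_A)=\pm\int_{S^n\times\Delta_1}\epsilon^*\alpha_B .
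\]
The last integral is the degree of the map $S^n\times D^p\to S^b$ which sends $(z,u_1)$ to the direction of $(u_1,z_*+\chi(u_1)(z-z_*))$. A point $(0,z)$ has one preimage, and it is regular, so the degree is $\pm1$. Replacing $\beta$ by $-\beta$ if necessary, we obtain (i).
\end{proof}

Let $M$ be a model manifold. We write it as $\partial(Z\times[0,1])$, where $Z\subset\IR^d$ is a boundary connected sum of standard copies of $S^a\times D^{d-a}$ with $a\leq j$. This gives $M$ a stable framing. The two factors of each summand, with their product normal framings, are flat. We call them the \emph{standard spheres}. Let $M^\circ$ be the complement of an open disk, and put $\Gamma(M)=\pi_e\Diff_\partial(M^\circ)$. We use the same symbol for an element of $\Gamma(M)$ and its image in $\pi_e\Diff(M)$. With integral homology, put
\[
\calt(M)=\bigoplus_{k=1}^{m/2}\bigl(H_{a_k}(M)\otimes H_{a_{m-k}}(M)\bigr)\ \oplus\ \bigl(H_j(M)\otimes H_l(M)\otimes H_l(M)\bigr).
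\]
Finally, let $Q$ be $S^j\times S^l$ with an open disk removed.

\begin{definition}
A \emph{barbell family} in $M$ is the image in $\Gamma(M)$ of $\beta$ under an orientation-preserving embedding $P_{a,b}\to M^\circ$, with $A$ and $B$ flat, of one of the following two kinds.
\begin{enumerate}
\item $(a,b)=(a_k,a_{m-k})$ with $1\leq k\leq m/2$. Its \emph{tensor} is $[A]\otimes[B]\in\calt(M)$.
\item $(a,b)=(l,j+l-1)$, and $B$ is the boundary of an embedded copy of $Q$, whose two factors represent $x\in H_j(M)$ and $v\in H_l(M)$. Its \emph{tensor} is $x\otimes[A]\otimes v\in\calt(M)$.
\end{enumerate}
\end{definition}

The standard spheres give a basis of $\calt(M)$, and each basis element is the tensor of a barbell family. Indeed, no two of its factors have complementary dimension, so we can take disjoint parallel copies of them and join these by arcs. For the second kind we also use the diffeomorphism
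\[
Q\times D^{j-l}\cong(S^j\times D^j)\,\natural\,(S^l\times D^{d-l}),
\]
obtained by pushing the two factors apart. When both factors are flat, the stable framing of $Q$ is the restriction of the product framing of $S^j\times S^l$, so $\partial Q$ is flat. We choose such a family for each basis element and extend linearly to
\[
\Psi\colon\calt(M)\to\Gamma(M).
\]

\begin{lemma}\label{lem:formula}
For a barbell family, $T_t$ vanishes on $t^\perp/\IC t$ and preserves $V$. For $y,y'\in V$, the number $(T_t\hat y,\hat y')$ equals
\begin{align*}
&y(A)\,\overline{y'(B)}-(-1)^l\,y(B)\,\overline{y'(A)} &&\text{for the first kind,}\\
\pm i\,t(x)\bigl(&y(A)\,\overline{y'(v)}+(-1)^l\,y(v)\,\overline{y'(A)}\bigr)&&\text{for the second kind.}
\end{align*}
The undetermined sign depends only on $n$ and $d$. In particular, $T_t$ depends only on the tensor, and does so linearly.
\end{lemma}

\begin{proof}
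Since $H^j(P_{a,b})=0$, we may take $h$ to vanish near $P_{a,b}$, and then take $\xi=0$. The forms $\hat y$ are closed on $P_{a,b}$. So Lemma \ref{lem:barbell} (i) expresses $(T_t\hat y,\hat y')$ through the integrals of $\hat y$ and $\overline{\hat y'}$ over $A$ and $B$.

If $y\in t^\perp$, these integrals vanish for degree reasons. Let $y\in V$. Then $w$ has degree at least $j+l-1$, so it contributes only if $y$ has degree $l$ and the sphere is $B=\partial Q$. In that case
\[
\hat y(B)=-i\int_{\partial Q}w=-i\int_Qh\wedge y=\pm i\,t(x)\,y(v),
\]
because $h$ vanishes near $\partial Q$. The formulas follow, as $ab\equiv l\pmod 2$ for both kinds.
\end{proof}

The following is proved in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:rigidity}
The group $\Gamma(M)$ is finitely generated. An integer combination of barbell families has finite order in $\Gamma(M)$ if the corresponding combination of tensors is zero.
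\end{lemma}

Suppose that one type of summand occurs $\rho$ times in $M$. The classes dual to its first and to its second factors span a subspace $\IQ^\rho\oplus\IQ^\rho$ of $H^*(M;\IQ)$. A subspace of the form $U\oplus U^\perp$, with the orthogonal complement taken in the standard inner product, is called \emph{split}. A \emph{split Lagrangian} of $M$ is a sum of split subspaces, one for each type. We regard the components of an element of $\calt(M)$ as multilinear forms on cohomology.

\begin{theorem}\label{thm:extension}
Let $M$ be a model manifold with $g\geq2$. There is an integer $c>0$ such that $E_{c\Psi(\sigma)}$ bounds whenever $\sigma\in\calt(M)$ vanishes on some split Lagrangian.
\end{theorem}

\begin{proof}
Let $c$ annihilate the torsion of $\Gamma(M)$, and that of $\Gamma(M')$ for each $M'$ obtained from $M$ by omitting one summand. As $g\geq2$, these are model manifolds.

\emph{Step 1.} Suppose that every $U$ is a coordinate subspace. Then the Lagrangian vanishes on exactly one standard sphere of each summand. Fill in these spheres, and let $W$ be the boundary connected sum of the resulting products of a disk and a sphere. The classes that extend over $W$ form a subgroup of $\pi_e\Diff(M)$. Every basis element occurring in $\sigma$ has a factor $S$ that is filled in $W$. So it suffices to show that $c\psi$ extends, where $\psi$ is the chosen barbell family of such a basis element.

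The family $\psi$ is built from parallel copies of standard spheres, none of which is dual to $S$. So we may assume that its construction takes place away from $S$. Surgery on $S$ turns $M$ into some $M'$, and $\psi$ extends over the trace of the surgery as a product. On $M'$ it is again a barbell family. Its tensor is now zero, since a parallel copy of $S$ bounds a framed disk in $M'$, and so is flat and null-homologous. By Lemma \ref{lem:rigidity}, $c\psi=0$ in $\Gamma(M')$. Since $W$ is the union of the trace and a filling of $M'$, the family $c\psi$ extends over $W$.

\emph{Step 2.} In general, each $U$ can be moved to a coordinate subspace by an element of $SL_\rho(\IZ)$. Handle slides realize these matrices by an orientation-preserving diffeomorphism of $Z$. After twisting the handles, it preserves the stable framing up to homotopy. Here we use that $\pi_aSO(d-a)\to\pi_aSO$ is onto for $a<j$, and also for $a=j$ since $j\neq1,3,7$.

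The induced diffeomorphism $f$ of $M=\partial(Z\times[0,1])$ preserves the span of the first factors, the span of the second factors, and the intersection form. Thus $f_*\sigma$ is as in Step 1. We may assume that $f$ is the identity on the disk removed from $M$. Conjugation by $f$ takes barbell families to barbell families, and acts on their tensors by $f_*$. By Lemma \ref{lem:rigidity},
\[
f\circ c\Psi(\sigma)\circ f^{-1}=c\Psi(f_*\sigma).
\]
So $E_{c\Psi(\sigma)}$ is isomorphic to $E_{c\Psi(f_*\sigma)}$, which bounds.
\end{proof}

\section{Bundles associated to polynomials}

We give $\IQ^{2g}=\IQ^g\oplus\IQ^g$ its standard symplectic form. A \emph{pencil} on $\IQ^{2g}$ consists of a symmetric unimodular integer matrix $G$ and a square matrix $S(t)$ of integral linear forms in $t\in\IQ^{2g}$, such that $GS(t)$ is symmetric. It is \emph{metabolic on} a subspace $L\subset\IQ^{2g}$ if some rational Lagrangian for $G$ is invariant under all $S(t)$ with $t\in L$. Eigenvalues are counted with algebraic multiplicity.

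The results of the introduction rest on three lemmas, which pass from pencils to bundles, from polynomials to pencils, and from varieties to polynomials.

\begin{lemma}\label{lem:pencil}
To a pencil one can associate a model manifold $M$ with $H^j(M;\IQ)=\IQ^{2g}$, depending only on $g$ and the size of $G$, and a tensor $\sigma\in\calt(M)$, such that:
\begin{enumerate}
\item Let $c\neq 0$ be an integer, $t\neq0$, and $\nu>0$. The multiplicity of $i(4c^m\nu)^{1/m}$ as an eigenvalue of $T_t(c\Psi(\sigma))$ is the number of eigenvalues of $S(t)$ equal to $\pm\nu$.
\item If the pencil is metabolic on a split subspace of $\IQ^{2g}$, then $\sigma$ vanishes on a split Lagrangian of $M$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:polynomial}
Let $F$ be a homogeneous integer polynomial of odd degree $k\geq3$ on $\IQ^{2g}$. There is a pencil $(G_F,S_F)$, whose size depends only on $g$ and $k$, such that:
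\begin{enumerate}
\item The characteristic polynomial of $S_F(t)$ is $\lambda^k-2\,k!\,F(t)$ times a power of $\lambda$.
\item The pencil is metabolic on every subspace on which $F$ vanishes.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:variety}
Let $X\subset\IP^{r-1}$ be given by homogeneous integer equations, where $r\geq2$, and let $g=r^2$. There are homogeneous integer polynomials $F_1,\dots,F_N$ on $\IQ^{2g}$, of a common odd degree $k\geq3$, such that the Lagrangians on which they all vanish are split and correspond bijectively to $X(\IQ)$. The numbers $N$ and $k$ depend only on $r$ and on the number and degrees of the equations.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Take $F_1,\dots,F_N$ from Lemma \ref{lem:variety}. Let $\mathcal E$ be a set of representatives, up to sign, of the non-zero vectors in $\{-1,0,1\}^N$. For $\varepsilon\in\mathcal E$ put $F_\varepsilon=\sum_a\varepsilon_aF_a$. Apply Lemma \ref{lem:pencil} to the direct sum of the pencils of all $F_\varepsilon$. With $c$ as in Theorem \ref{thm:extension}, define
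\[
E_X=E_{c\Psi(\sigma)} .
\]

If $X$ has a rational point, all $F_\varepsilon$ vanish on a split subspace. Then $\sigma$ vanishes on a split Lagrangian, and $E_X$ bounds by Theorem \ref{thm:extension}. So (i) implies (ii), which clearly implies (iii).

Assume (iii), and let $L$ be the Lagrangian of Theorem \ref{thm:parity}. Suppose that $\Sigma=\sum_a|F_a(t)|$ is positive for some $t\in L$. If exactly $b$ of the numbers $F_a(t)$ are zero, then exactly $3^b$ elements $\varepsilon\in\mathcal E$ satisfy $|F_\varepsilon(t)|=\Sigma$. As $k$ is odd, exactly $3^b$ eigenvalues of $S(t)$ are equal to $\pm(2\,k!\,\Sigma)^{1/k}$. By Lemma \ref{lem:pencil} (i), $T_t$ has a purely imaginary eigenvalue of odd multiplicity, a contradiction. So all $F_a$ vanish on $L$, and $X$ has a rational point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
For a prime $p$, let $\sigma_p$ be the tensor associated to the pencil of $F_p(x,y)=x^3-py^3$, with $g=1$. We show that the bundles $E_{\Psi(\sigma_p)}$ are linearly independent in $\Omega_d(S^n)$.

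Otherwise a non-empty disjoint union of such bundles bounds, say with primes $p_a$ and orientations $\varepsilon_a=\pm1$, where equal primes have equal orientations. Each bundle contains a trivial disk bundle, so the union is cobordant to the fiberwise connected sum. The fiber of this sum is a model manifold. Its middle cohomology is an orthogonal sum of planes $U_a=\IQ^2$, with forms $\varepsilon_a\det$. By Lemma \ref{lem:formula}, the operator $T_t$ on $V$ is the direct sum of the operators of the summands, evaluated at the components $t_a$ of $t$. (Reversing an orientation changes the sign of the pairing, but not the operator.)

Let $L$ be the Lagrangian of Theorem \ref{thm:parity}. Its projection to $U_1$ is non-zero, since $U_1$ is not isotropic. The forms $F_p$ have no non-trivial rational zero. So for each $t\in L$ with $t_1\neq0$, the parity principle provides $a\neq1$ with $F_{p_a}(t_a)=\pm F_{p_1}(t_1)$. As polynomial functions on $L$ form a domain, one index $a$ and one sign work on all of $L$.

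The image of $L$ in $U_1\oplus U_a$ contains its own annihilator. By the last equation it meets $U_1$ and $U_a$ trivially. It is therefore Lagrangian, and is the graph of some $\gamma\in GL_2(\IQ)$ with
\[
\det\gamma=-\varepsilon_1\varepsilon_a,\qquad F_{p_a}\circ\gamma=\pm F_{p_1}.
\]
Comparing the discriminants $-27p^2$ gives $p_a=p_1$, and so $\det\gamma=-1$. The Hessian of $F_p$ is a multiple of $xy$, so $\gamma$ is diagonal or antidiagonal. It is not antidiagonal because $p$ is not a cube. Then $\gamma=\pm1$, which contradicts $\det\gamma=-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:undecidable}]
Every recursively enumerable set of integers is Diophantine over $\IZ$ \cite{Matiyasevich}, and $\IZ$ is Diophantine over $\IQ$ \cite{BB}. So there is an integer polynomial $f(a;y_1,\dots,y_s)$ such that the set of $a\in\IZ$ for which it has a rational zero is not recursive.

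We pass to projective varieties by a device of R.~Robinson; see \cite[II.7]{Smorynski}. Let $X_a$ be defined by the homogenization of $f(a;-)$ with a variable $y_0$, and by
\[
y_0^2=u^2-2w^2,\qquad u^2=y_1^2+\dots+y_s^2+z_1^2+\dots+z_4^2 .
\]
In a rational solution with $y_0=0$, all coordinates vanish. Conversely, a rational zero of $f(a;-)$ extends to a solution with $y_0=1$, by Pell's equation and the four-square theorem. So $X_a$ has a rational point exactly when $f(a;-)$ has a rational zero.

The manifold $M$ and the homomorphism $c\Psi$ can be chosen independently of $a$, and the tensor $\sigma$ is computed from $a$ by the explicit formulas below. An algorithm as in the statement would therefore decide a non-recursive set. The group $\pi_{n-1}\Diff(M)$ is finitely generated by \cite[Theorem A]{BKK}.
\end{proof}

\begin{remarks*}
The proofs of both theorems remain valid if the clutching classes are multiplied by a common non-zero integer. This has two consequences.
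\begin{enumerate}
\item Since $\pi_nMTSO(d)$ is finite, we can arrange that the Pontryagin--Thom maps $S^n\to\Omega^\infty MTSO(d)$ of all our bundles are homotopic to constant maps.
\item Both theorems hold over every finite complex $B$ with maps $S^n\to B\to S^n$ whose composite has non-zero degree. Examples are the products $S^3\times Y$ and the compact connected non-abelian Lie groups.
\end{enumerate}
\end{remarks*}

We turn to the three lemmas.

\begin{proof}[Proof of Lemma \ref{lem:pencil}]
Let $\rho$ be twice the size of $G$. Let $M$ have $g$ summands $S^j\times S^j$ and $\rho$ summands of every other type. Denote the standard spheres of dimension $a_k$ by $v_{k,\alpha}$, $1\leq\alpha\leq\rho$, so that $v_{k,\alpha}$ and $v_{m-1-k,\alpha}$ lie in the same summand.

Let $J$ be the rotation of $\IZ^2$ by a right angle. Put $(J_1,J_2)=(J,1)$ if $l$ is even, and $(J_1,J_2)=(1,J)$ if $l$ is odd. Define
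\[
C=G\otimes J_1,\qquad Y(t)=S(t)G^{-1}\otimes J_2 .
\]
Then $C^T=-(-1)^lC$ and $Y^T=(-1)^lY$. The entries of $Y$ are elements of $H_j(M)$, and we set
\[
\sigma=\sum_{k=1}^{m/2-1}\sum_\alpha v_{k,\alpha}\otimes v_{m-k,\alpha}
+\sum_{\alpha,\alpha'}C_{\alpha\alpha'}\,v_{m/2,\alpha}\otimes v_{m/2,\alpha'}
+\sum_{\alpha,\alpha'}Y_{\alpha\alpha'}\otimes v_{0,\alpha}\otimes v_{0,\alpha'} .
\]

By Lemma \ref{lem:formula}, $T_t(\Psi(\sigma))$ permutes the summands of $V$ cyclically:
\[
H^{a_{m-1}}\to H^{a_{m-2}}\to\dots\to H^{a_0}\to H^{a_{m-1}} .
\]
In the dual bases, the arrow starting at $H^{a_{m/2}}$ is $\pm2C$, the last arrow is $\pm2iY(t)$, and all others are $\pm1$. The composite is $\pm4i\,S(t)\otimes J$, and $iJ$ has eigenvalues $\pm1$. So the characteristic polynomial of $T_t(c\Psi(\sigma))$ on $V$ is
\[
\prod_\theta\bigl(\lambda^{2m}-16\,c^{2m}\theta^2\bigr),
\]
where $\theta$ runs over the eigenvalues of $S(t)$. Since $m$ is even, (i) follows.

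For (ii), let $L$ be the split subspace and $U$ the invariant Lagrangian for $G$. Take $L$ in degree $j$. In degree $a_k$, take $GU\otimes\IQ^2$ if $k<m/2$, and $U\otimes\IQ^2$ if $k\geq m/2$. This is a split Lagrangian, because $(GU)^\perp=U$. The first two sums in $\sigma$ vanish on it because $u^TGu'=0$ for $u,u'\in U$. The third vanishes because
\[
(Gu)^TS(t)G^{-1}(Gu')=u^TGS(t)u'=0\qquad\text{for }t\in L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:polynomial}]
We use a self-adjoint version of the usual linearization of a polynomial. Let
\[
A=\bigoplus_{i=1}^{k-1}(\IZ^{2g})^{\otimes i}.
\]
Give $\IZ z\oplus\IZ z'\oplus A\oplus A^*$ the form $G_F$ which is $\langle1\rangle\oplus\langle-1\rangle$ on the first two summands and hyperbolic on $A\oplus A^*$. Let $\tilde F$ be the integral symmetric multilinear form with $\tilde F(t^{\otimes k})=k!\,F(t)$. Define $R(t)$ to be zero on $z'$ and $A^*$, and
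\[
R(t)z=t,\qquad
R(t)u=\begin{cases}t\otimes u&\text{for }u\in(\IZ^{2g})^{\otimes i},\ i<k-1,\\
\tilde F(t\otimes u)\,z&\text{for }u\in(\IZ^{2g})^{\otimes(k-1)}.\end{cases}
\]
Put $S_F(t)=R(t)+R(t)^\dagger$, where $\dagger$ denotes the adjoint for $G_F$.

Grade the lattice by $\IZ/k$, with $z$ and $z'$ in degree $0$, the $i$-th tensor power in degree $i$, and its dual in degree $-i$. Then $S_F(t)$ has degree one. So its non-zero eigenvalues are the $k$-th roots of the non-zero eigenvalues of $S_F(t)^k$ in degree $0$. For $0<i<k$ we have $R^iz\in A$ and $(R^\dagger)^iz\in A^*$, while $R^\dagger$ vanishes on $A$ and $R$ vanishes on $A^*$. Hence
\[
S_F(t)^kz=R(t)^kz+(R(t)^\dagger)^kz=2\,k!\,F(t)\,z,\qquad S_F(t)z'=0 .
\]
This proves (i).

If $F$ vanishes on $L$, so does $\tilde F$. Let $A_L=\bigoplus_iL^{\otimes i}$, with annihilator $A_L^\perp\subset A^*\otimes\IQ$. The Lagrangian $\IQ(z+z')\oplus A_L\oplus A_L^\perp$ is invariant under $R(t)$ for $t\in L$. Being its own annihilator, it is also invariant under $R(t)^\dagger$.
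\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:variety}]
Write the elements of $\IQ^{2g}$ as $(x_1,\dots,x_r;p_1,\dots,p_r)$, with $x_a,p_a\in\IQ^r$. Consider the following polynomials:
\begin{enumerate}
\item the inner products $p_a\cdot x_b$, for all $a$ and $b$;
\item the coordinates of $x_1\wedge x_2$, and $\det(p_1,\dots,p_r)$;
\item the equations of $X$, applied to $x_1$.
\end{enumerate}
A Lagrangian $L$ on which a quadratic form vanishes is invariant under the corresponding element of the symplectic Lie algebra. For $p_a\cdot x_b$, this element sends a tuple to the tuple whose $x_a$-entry is $-x_b$, whose $p_b$-entry is $p_a$, and whose other entries are zero. The sum over $a=b$ separates the $x$-coordinates from the $p$-coordinates, and on each part the individual operators are, up to sign, the matrix units.

Thus (i) vanishes on $L$ exactly when $L=U^{\oplus r}\oplus(U^\perp)^{\oplus r}$ for a subspace $U\subset\IQ^r$. Such an $L$ is split. Then (ii) vanishes exactly when $U$ is a line, and (iii) vanishes exactly when this line is a point of $X$.

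Finally, multiply each polynomial by all monomials of a suitable degree, so as to reach a common odd degree $k\geq3$. This does not change their common zero set.
\end{proof}

\appendix

\section{Rational homotopy of diffeomorphisms of model manifolds}\label{sec:appendix}

We prove Lemma \ref{lem:rigidity}. Write $\widetilde\Diff$ for block diffeomorphisms and $\aut$ for homotopy automorphisms. We use the following results.
\begin{enumerate}
\item If a closed manifold has even dimension at least $6$ and finite fundamental group, then the homotopy groups of its diffeomorphism group are finitely generated \cite[Theorem A]{BKK}.
\item If a compact $d$-manifold $N$ is $k$-connected, with $k\geq2$ and $k+1<d/2$, then the map
\[
\widetilde\Diff_\partial(D^d)/\Diff_\partial(D^d)\to\widetilde\Diff_\partial(N)/\Diff_\partial(N)
\]
is $(2k-2)$-connected. This is a form of Morlet's lemma of disjunction \cite[Corollary 3.2]{BLR}.
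\item For even $d\geq 6$, the source of this map has trivial rational homotopy groups in degrees at most $d-5$ \cite[Theorem 4.1 and its proof]{RW}.
\item Let $N$ be simply connected and compact, of dimension at least $5$, with boundary a sphere. The stable derivative identifies the rational higher homotopy groups of $\widetilde\Diff_\partial(N)$ with those of the monoid of automorphisms of the stable tangent bundle which cover an element of $\aut_\partial(N)$ and fix the fiber over a boundary point \cite[Theorem 1.1]{BM}.
\item If moreover $N$ is homotopy equivalent to a wedge of spheres, then
\[
\pi_e\aut_\partial(N)\otimes\IQ\cong(\Der_\omega\IL)_e .
\]
Here $\IL$ is the free graded Lie algebra on the desuspended reduced rational homology of $N$, the element $\omega\in\IL$ represents the boundary, and $\Der_\omega$ denotes the derivations that annihilate $\omega$ \cite[Theorem 1.2]{BM}.
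\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:rigidity}]
The group $\Diff_\partial(M^\circ)$ is the homotopy fiber of the evaluation map from $\Diff(M)$ to the frame bundle of $M$. So $\Gamma(M)$ is finitely generated by (i).

\emph{Step 1.} Using the stable framing, the derivative defines a homomorphism $\Gamma(M)\to[S^e\wedge M^\circ,SO]$. Let $\Gamma_0$ be its kernel. It contains all barbell families, by Lemma \ref{lem:barbell} (ii).

The manifold $M^\circ$ is $(l-1)$-connected, and $n\leq 2l-4$ and $n\leq d-5$. By (ii) and (iii), the map $\Gamma(M)\to\pi_e\widetilde\Diff_\partial(M^\circ)$ is rationally injective. By (iv) and (v), $\Gamma_0\otimes\IQ$ injects into $(\Der_\omega\IL)_e$.

\emph{Step 2.} We compute this vector space. Denote by $U$ and $V_k$ the desuspensions of $H_j(M;\IQ)$ and $H_{a_k}(M;\IQ)$. They have degrees $me$ and $(m+1+2k)e/2$. The element $\omega$ is a signed sum of the brackets of dual standard spheres. Poincar\'e duality therefore identifies $(\Der_\omega\IL)_e$ with the kernel of the bracket map
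\[
\Bigl(U\oplus\bigoplus_kV_k\Bigr)\otimes\IL\to\IL
\]
in total degree $d-2+e=(2m+1)e$.

A word of this degree contains an even number of letters from the $V_k$, since their degrees are odd multiples of $e/2$. Four such letters already have degree at least $(2m+2)e$. There is at least one, since $m$ does not divide $2m+1$. So there are exactly two, and the word has type $(V_k,V_{m-k})$ or $(U,V_0,V_0)$.

For $1\leq k<m/2$, the first type contributes a kernel isomorphic to $V_k\otimes V_{m-k}$. For $k=m/2$ the kernel is the exterior square of $H_{a_{m/2}}(M;\IQ)$ if $l$ is even, and the symmetric square if $l$ is odd.

For the second type, the source is $(U\otimes[V_0,V_0])\oplus(V_0\otimes[V_0,U])$. Its second summand maps isomorphically onto the part of $\IL$ of that type. So the kernel is isomorphic to $U\otimes[V_0,V_0]$. Here $[V_0,V_0]$ is the symmetric square of $H_l(M;\IQ)$ if $l$ is even, and the exterior square if $l$ is odd.

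\emph{Step 3.} Consider the homomorphism $\varphi\mapsto(T_t(\varphi))_{t\neq0}$ on $\Gamma_0$. By Lemma \ref{lem:formula}, its value on $\Psi(\sigma)$ records exactly the image of $\sigma$ in the tensor products and squares listed in Step 2. So the rank of its image is at least $\dim(\Der_\omega\IL)_e$, which by Step 1 is at least the rank of $\Gamma_0$. Its kernel is therefore finite. By Lemma \ref{lem:formula} again, this kernel contains every combination of barbell families whose tensor is zero.
\end{proof}

\end{document}
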